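\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Orb}{\mathcal O}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{On the non-flatness of surface bundles over $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\ge2$ we construct a bundle of closed genus-$g$ surfaces over a closed $3$-manifold that has no flat structure of class $C^r$ for any $r>1$. Non-flat surface bundles were previously known over bases of dimension at least four. The same method shows that the braid group and the pure braid group on $n$ strands are not realized by $C^r$ diffeomorphisms of the disk when $n\ge4$, which is the optimal range.
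\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\ge2$, and let $\Diff^r(\Sigma_g)$ be its group of orientation-preserving $C^r$ diffeomorphisms. By Earle--Eells \cite{EE}, oriented $\Sigma_g$-bundles over a connected manifold $M$ correspond to conjugacy classes of \emph{monodromy} homomorphisms $\rho:\pi_1(M)\to\Mod(\Sigma_g)$. The bundle has a \emph{flat structure of class $C^r$} if there is a homomorphism $\sigma$ for which the composition
\[
\pi_1(M)\xrightarrow{\ \sigma\ }\Diff^r(\Sigma_g)\longrightarrow\Mod(\Sigma_g)
\]
equals $\rho$. We then call $\sigma$ a \emph{lift} of $\rho$, and say that $\rho$ is \emph{realized} by $C^r$ diffeomorphisms. Geometrically, a flat structure is a foliation of the total space transverse to the fibers. Deciding which bundles are flat is the problem behind the non-lifting theorems for mapping class groups and braid groups; see the survey \cite{MT}.

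Morita \cite{Morita} found the first non-flat surface bundles. His obstruction is a characteristic class of degree six. Later proofs that $\Mod(\Sigma_g)$ does not lift are due to Franks--Handel \cite{FH}, Bestvina--Church--Souto \cite{BCS} and Salter--Tshishiku \cite{ST} for $C^1$ diffeomorphisms, and to Markovic \cite{Markovic}, Markovic--\v Sari\'c \cite{MS} and Chen \cite{Chen19} for homeomorphisms. Since every finitely presented group is the fundamental group of a closed $4$-manifold, each of these theorems produces non-flat bundles over $4$-manifolds. They do not reach dimension three. Their proofs depend on torsion, on braid relations or on large commuting subgroups, and these are scarce in $3$-manifold groups. To our knowledge, no non-flat bundle with closed fiber was known over a base of dimension less than four.

\begin{theorem}\label{thm:main}
There is a closed, orientable, aspherical $3$-manifold $M$ such that for every $g\ge2$, some smooth $\Sigma_g$-bundle over $M$ has no flat structure of class $C^r$ for any $r>1$.
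\end{theorem}

The manifold $M$ is an explicit graph manifold. The bundle bounds a bundle over a $4$-manifold, so no characteristic number detects the obstruction.

We also apply the method to braid groups. Let $X_n\subset\D^2$ consist of $n$ interior points. The braid group $B_n$ is the group of components of $\Diff^r(\D^2,\partial\D^2,X_n)$, the group of diffeomorphisms that fix the boundary pointwise and preserve $X_n$. Let $PB_n\le B_n$ be the pure braid group. Salter--Tshishiku \cite{ST} proved that $B_n$ is not realized by $C^1$ diffeomorphisms for $n\ge5$, and noted that their argument does not apply to $PB_n$. Chen ruled out homeomorphisms for $B_n$ when $n\ge6$ \cite{Chen19}, and area-preserving homeomorphisms for $PB_n$ when $n\ge9$ \cite{Chen20}. On the other hand, $B_3$ is realized by smooth diffeomorphisms \cite[\S4]{MT}. Mann--Tshishiku ask about $B_4$ and about $PB_n$ \cite[Questions 3.10 and 3.12]{MT}.

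\begin{theorem}\label{thm:braid}
Let $r>1$ and $n\ge4$. Then neither $PB_n$ nor $B_n$ is realized by $C^r$ diffeomorphisms of the disk.
\end{theorem}

\begin{remark}
The assumption $r>1$ is used in Steps 3 and 4 of Section \ref{sec:proof}. We do not know whether the bundle in Theorem \ref{thm:main} is flat in class $C^1$ or $C^0$, or whether it becomes flat over a finite cover of $M$. The proof depends on commuting elements of $\pi_1(M)$, and gives no obstruction when the base is a surface.
\end{remark}

The proofs have two ingredients. The first is topological. A twist map of an annulus cannot be a product of maps that commute with it, if each factor fixes pointwise an arc across the annulus. The second supplies these arcs. A realization of a Dehn twist that commutes with a suitable map of positive entropy has a power that fixes stable and unstable manifolds of that map pointwise. Each factor needs only one such commuting partner. The required commutation relations therefore form a tree, which allows them to hold in a $3$-manifold group.

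Several of these ideas have precedents. Markovic \cite{Markovic} used commuting Anosov-type classes to locate realizations of Dehn twists, and Franks--Handel \cite{FH} used commuting pseudo-Anosov classes to find fixed points. Chen--Markovic \cite{CM} compared rotation numbers in the annulus of a Dehn twist with relations in its centralizer, assuming that area is preserved. Proposition \ref{prop:twist} below needs no invariant measure; its use of invariant open sets with bounded components is in the spirit of Koropecki--Tal \cite{KT}. Lemma \ref{lem:saddle} is a version of a classical argument about centralizers, found in work of Kopell \cite{Kopell}, Palis--Yoccoz \cite{PY} and Katok \cite{Katok96}.

Section \ref{sec:bundle} constructs the manifold $M$ and the bundle. Section \ref{sec:proof} proves Theorem \ref{thm:main}, and Section \ref{sec:braid} proves Theorem \ref{thm:braid}.

\section{From relations to bundles}\label{sec:bundle}

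For $m\ge3$, define
\[
\Gamma_m=\big\langle\, t,\ s_1,\dots,s_m,\ y_1,\dots,y_m\ \big|\ s_1\cdots s_m=t,\ \ [t,s_i]=[s_i,y_i]=1\ \ (1\le i\le m)\,\big\rangle .
\]

\begin{proposition}\label{prop:manifold}
The group $\Gamma_m$ is a retract of the fundamental group of a closed, orientable, aspherical $3$-manifold $M_m$.
\end{proposition}

\begin{proof}
Let $P$ be a sphere with $m$ holes, with boundary loops $\delta_1,\dots,\delta_m$ satisfying $\delta_1\cdots\delta_m=1$. Let $t\in\pi_1(P\times S^1)$ be the class of the circle factor. Put $s_1=\delta_1t$, and $s_i=\delta_i$ for $i\ge2$. Then $s_1\cdots s_m=t$, and $t,s_i$ is a basis for the fundamental group of the $i$th boundary torus.

Let $Q$ be a pair of pants. Attach a copy of $Q\times S^1$ to the $i$th torus, identifying a boundary loop of $Q$ with $t$ and the circle factor with $s_i$. The group of this copy is $F(t,y_i)\times\langle s_i\rangle$, where $F$ denotes a free group. By van Kampen's theorem, the resulting compact orientable manifold $N$ has fundamental group $\Gamma_m$.

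Let $M_m$ be the double of $N$. It is assembled from aspherical pieces along incompressible tori, so it is aspherical. The folding map retracts it onto $N$.
\end{proof}

We now define a homomorphism $\Gamma_{12}\to\Mod(\Sigma_g)$. Write $T_x$ for the Dehn twist about a curve $x$. Choose a curve $c$ that cuts $\Sigma_g$ into a one-holed torus $L$ and a surface $R$, and choose simple closed curves $a,b\subset L$ meeting once. The chain relation \cite[\S4.4]{FM} states that $(T_aT_b)^6=T_c$. Thus
\[
T_{x_1}\cdots T_{x_{12}}=T_c,
\]
where $x_i=a$ for odd $i$ and $x_i=b$ for even $i$.

\begin{lemma}\label{lem:curves}
For each $i$ there are simple closed curves $u_i,v_i$, disjoint from $x_i$ and meeting once, such that the span of $[u_i]$ and $[v_i]$ in $H_1(\Sigma_g;\Z)=H_1(L)\oplus H_1(R)$ lies in neither summand.
\end{lemma}

\begin{proof}
Take simple closed curves $a',b'\subset R$ meeting once. The complement of $x_i\cup a'\cup b'$ is connected. Hence we can join $a'$ to a parallel copy of $x_i$ by a band that misses $x_i$ and $b'$. Let $u_i$ be the band sum, and let $v_i=b'$. Then $[u_i]=[a']\pm[x_i]$ is not in $H_1(R)$, and $[v_i]$ is not in $H_1(L)$.
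\end{proof}

Twists about disjoint curves commute, so the formulas
\[
\rho(t)=T_c,\qquad \rho(s_i)=T_{x_i},\qquad \rho(y_i)=T_{u_i}T_{v_i}^{-1}
\]
define a homomorphism $\rho:\Gamma_{12}\to\Mod(\Sigma_g)$. Let $M=M_{12}$, and let $E\to M$ be the bundle with monodromy
\[
\pi_1(M)\longrightarrow\Gamma_{12}\xrightarrow{\ \rho\ }\Mod(\Sigma_g).
\]
It extends over $N\times[0,1]$, whose boundary is $M$. A flat structure on $E$ would restrict to a lift of $\rho$. Theorem \ref{thm:main} therefore follows once we show that $\rho$ has no lift to $\Diff^r(\Sigma_g)$ for $r>1$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The proof has five steps. Steps 1 and 2 concern homeomorphisms of a strip. Steps 3 and 4 show that any lift of $\rho(s_i)$ has a power that fixes loops crossing $c$. Step 5 combines the two parts.

\para{Step 1: A constraint on twist maps}
Let $\mathbb S=\R\times[0,1]$. Let $\theta:\mathbb S\to\R$ be the first coordinate, and let $T$ be translation by $1$ in that coordinate. Denote by $\mathcal H$ the group of homeomorphisms of $\mathbb S$ that commute with $T$ and preserve each boundary line. Every $F\in\mathcal H$ has translation numbers $\tau_0(F)$ and $\tau_1(F)$ on the two boundary lines.

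\begin{definition}
An element $\Phi\in\mathcal H$ is \emph{narrow} if there is a constant $D$ such that $\theta(V)$ has diameter at most $D$ for every component $V$ of $\mathbb S\setminus\Fix(\Phi)$.
\end{definition}

\begin{proposition}\label{prop:twist}
Suppose that $F=\Phi_1\cdots\Phi_m$, where each $\Phi_i\in\mathcal H$ is narrow and commutes with $F$. Then $\tau_0(F)=\tau_1(F)$.
\end{proposition}

\begin{proof}
If both numbers vanish there is nothing to prove. By symmetry, assume $\tau:=\tau_0(F)\ne0$. For $n\in\Z$ and $z\in\mathbb S$, put
\[
d_n(z)=\theta(F^nz)-\theta(z),\qquad e(z)=\sup_{n\in\Z}|d_n(z)-n\tau|\in[0,\infty].
\]
These functions descend to the compact annulus $\mathbb A=\mathbb S/T$. The function $e$ is finite on the boundary circle $\partial_0$ covered by $\R\times\{0\}$.

Let $D$ be a constant that works for all the $\Phi_i$. A point $z\notin\Fix(F)$ is moved by some $\Phi_i$, so it lies in a component $V$ of the open set $\mathbb S\setminus\Fix(\Phi_i)$. Since $F$ commutes with $\Phi_i$, every $F^n(V)$ is also such a component. Hence
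\begin{equation}\label{eq:local}
|d_n(z)-d_n(z')|\le2D\qquad\text{for all }z'\in V\text{ and }n\in\Z .
\end{equation}

Let $Z\subset\mathbb A$ be the image of $\Fix(F)$. It is closed, and it misses $\partial_0$ because $\tau\ne0$. Let $\Omega$ be the component of $\mathbb A\setminus Z$ containing $\partial_0$. This set is open and invariant, and $\overline\Omega\setminus\Omega\subset Z$. By \eqref{eq:local} and connectedness, $e$ is finite and locally bounded on $\Omega$.

We claim that $e$ is bounded on $\Omega$. Consider the compact set
\[
K=\{z\in\overline\Omega:\ |d_1(z)|\ge|\tau|/2\}.
\]
It lies in $\Omega$, since $d_1$ vanishes on $Z$. So $e\le C$ on $K$ for some constant $C$. Every orbit in $\Omega$ meets $K$. Otherwise $|d_n|\le n|\tau|/2$ for all $n\ge1$ at a point of the orbit, and $e$ would be infinite there. For $z\in K$ we have $d_n(F^jz)=d_{n+j}(z)-d_j(z)$, so $e\le2C$ along the orbit of $z$. This proves the claim.

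Each $d_n$ is continuous, so $e\le2C$ on $\overline\Omega$. But $e=\infty$ on $Z$. Thus $\Omega$ is closed, and so $\Omega=\mathbb A$. In particular $e$ is finite on the other boundary circle, which gives $\tau_1(F)=\tau$.
\end{proof}

\para{Step 2: A criterion for narrowness}
We use the following lemma of Ker\'ekj\'art\'o; see \cite[\S2]{CK}. Given finitely many closed topological disks in the plane, the closure of any component of the intersection of their interiors is a closed topological disk.

\begin{lemma}\label{lem:narrow}
Let $\Phi\in\mathcal H$ and $k\ge1$. If $\Phi^k$ fixes pointwise a path joining the two boundary lines, then $\Phi$ is narrow.
\end{lemma}

\begin{proof}
The path contains an embedded arc $W$ that joins the boundary lines and meets them only in its endpoints. Compactify $\mathbb S$ to a closed disk by adding two points $\pm\infty$. The map $\Phi$ extends to this disk, preserves orientation, and fixes both added points.

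The arc $\Phi^j(W)$ cuts off a closed disk $\Delta_j$ containing $-\infty$, and $\Phi$ permutes $\Delta_0,\dots,\Delta_{k-1}$. Let $\Delta$ be the closure of the component of $\bigcap_j\operatorname{int}\Delta_j$ adjacent to $-\infty$. Then $\Delta$ is a $\Phi$-invariant closed disk. On the circle $\partial\Delta$, the map $\Phi$ preserves orientation and fixes $-\infty$. Every periodic point on this circle is therefore fixed.

Let $Y$ be the frontier of $\Delta\cap\mathbb S$ in $\mathbb S$. It lies in $\partial\Delta\cap\bigcup_j\Phi^j(W)$, so it is compact and consists of periodic points of $\partial\Delta$. Hence $Y\subset\Fix(\Phi)$.

Choose $C$ with $\theta(Y)\subset[-C,C]$. Since $Y$ separates the two ends of $\mathbb S$, a connected set missing $Y$ cannot meet both $\{\theta<-C\}$ and $\{\theta>C\}$. All translates $T^j(Y)$ also lie in $\Fix(\Phi)$. Thus $\Phi$ is narrow, with $D=2C+1$.
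\end{proof}

\para{Step 3: The centralizer of a saddle}
Let $\Orb$ be a hyperbolic periodic orbit of saddle type. An \emph{unstable branch} of $\Orb$ is one of the two open rays into which a point $o\in\Orb$ divides its unstable manifold $W^u(o)$. \emph{Stable branches} are defined in the same way. Branches contain no periodic points.

\begin{lemma}\label{lem:saddle}
Let $\psi$ be a $C^r$ diffeomorphism of a compact surface, $r>1$, and let $\phi$ be a $C^1$ diffeomorphism commuting with $\psi$. Let $\Orb$ be a periodic orbit of saddle type in the interior. Choose $q\ge1$ so that $\psi^q$ fixes each point of $\Orb$ and preserves each branch. Suppose that an unstable branch $B^u$ and a stable branch $B^s$ of $\Orb$ have a transverse intersection point. Then there are integers $k\ge1$ and $l$ such that $\phi^k\psi^{ql}$ is the identity on $B^u\cup B^s$.
\end{lemma}

\begin{proof}
Consider the fixed points of $\psi^q$ at which $D\psi^q$ has the same characteristic polynomial as it has along $\Orb$. They form a closed set. Each of them is isolated, because $1$ is not an eigenvalue. The set is therefore finite, and $\phi$ permutes it. So some positive power $\phi^j$ fixes each point of $\Orb$ and preserves each branch.

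The invariant manifolds are of class $C^r$. A $C^r$ contraction of a half-line with a hyperbolic fixed point is $C^1$-conjugate to its derivative; the usual Koenigs limit converges in $C^1$ because the logarithm of the derivative is H\"older. Hence there are $C^1$ immersions $\iota^u,\iota^s$ of $[0,\infty)$, which send $0$ into $\Orb$ and parametrize the two branches, in which $\psi^q$ acts linearly.

A map $\beta$ of $[0,\infty)$ that is differentiable at $0$ and commutes with $\xi\mapsto\lambda\xi$, where $\lambda>1$, is linear. Indeed, $\beta(\xi)=\lambda^n\beta(\lambda^{-n}\xi)\to\beta'(0)\xi$. So $\phi^j$ also acts linearly on both branches. Recording the two multipliers of $\phi^{jk'}\psi^{ql}$ for $(k',l)\in\Z^2$ gives a homomorphism
\[
\kappa:\Z^2\longrightarrow(\R_{>0})^2 .
\]

The image of $\kappa$ acts by multiplication on the set
\[
I=\{(\xi,\xi')\in(\R_{>0})^2:\ \iota^u(\xi)=\iota^s(\xi')\}.
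\]
The transverse intersection gives an isolated point of $I$, so the image of $\kappa$ is discrete. If it had rank two, it would be a lattice, and $I$ would accumulate at $(0,0)$. This is impossible, since sufficiently small local stable and unstable manifolds of $\Orb$ meet only in $\Orb$.

Thus $\kappa$ has a nonzero element $(k',l)$ in its kernel. We have $k'\ne0$, because $\kappa(0,1)$ has infinite order. After changing signs, take $k=jk'>0$.
\end{proof}

\para{Step 4: Produce fixed loops}
We need two results from dynamics. The first is due to Katok \cite{Katok80}. For this formulation, in terms of a single homoclinic class, see \cite[\S2]{BuCS}.

\begin{theorem}[Katok]\label{thm:katok}
Let $\psi$ be a $C^r$ diffeomorphism of a closed surface, $r>1$. Let $\mu$ be an ergodic invariant probability measure of positive entropy. There is a periodic orbit $\Orb$ of saddle type such that $\supp\mu$ lies in the closure of the set of transverse intersection points of $W^u(\Orb)$ and $W^s(\Orb)$.
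\end{theorem}

The second is Franks' semiconjugacy theorem \cite{Franks}.

\begin{theorem}[Franks]\label{thm:franks}
Let $\psi$ be a homeomorphism of a closed surface $S$, and let $A\in\SL_2(\Z)$ be hyperbolic. Suppose that $\eta:H_1(S;\Z)\to\Z^2$ satisfies $\eta\psi_*=A\eta$. Then there is a continuous map $h:S\to\T^2$ that induces $\eta$ and satisfies $h\psi=Ah$.
\end{theorem}

We will use repeatedly that the eigenlines of such a matrix $A$ are irrational.

\begin{definition}
Let $c$ be a simple closed curve in a surface. A loop \emph{crosses} $c$ if it is not freely homotopic to a loop disjoint from $c$. A homeomorphism $\phi$ is \emph{pinned across $c$} if there are $k\ge1$ and two loops $\alpha,\beta$ in the interior of the surface, with a common basepoint, such that:
\begin{enumerate}
\item $\phi^k$ fixes $\alpha$ and $\beta$ pointwise;
\item $\alpha$ and $\beta$ generate a non-cyclic subgroup of the fundamental group;
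\item $\alpha$ crosses $c$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:pinned}
Let $\phi,\psi\in\Diff^r(\Sigma_g)$, $r>1$, be commuting representatives of $T_{x_i}$ and $T_{u_i}T_{v_i}^{-1}$. Then $\phi$ is pinned across $c$.
\end{proposition}

\begin{proof}
Let $V\cong\Z^2$ be the span of $[u_i]$ and $[v_i]$, and let $\eta:H_1(\Sigma_g;\Z)\to V$ be the projection along the symplectic complement $V^\perp$. The map $\psi_*$ is the identity on $V^\perp$, and acts on $V$ by a matrix $A$ of trace $3$. Since $[x_i]\in V^\perp$, we have
\[
\eta\psi_*=A\eta,\qquad \eta\phi_*=\eta .
\]
Let $h:\Sigma_g\to\T^2$ be given by Theorem \ref{thm:franks}. The curves $u_i$ and $v_i$ meet once, so $h$ has degree $\pm1$ and is surjective.

It follows that Lebesgue measure on $\T^2$ is the image under $h$ of a $\psi$-invariant probability measure $\mu$. Lebesgue measure is ergodic for $A$, so by passing to an ergodic component we may take $\mu$ ergodic. Then $\mu$ has positive entropy, and $h(\supp\mu)=\T^2$. Let $\Orb$ be given by Theorem \ref{thm:katok}, and choose $q$ as in Lemma \ref{lem:saddle}.

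The matrix $A^q$ has finitely many fixed points on $\T^2$. Hence there is a transverse intersection point $z$ of $W^u(\Orb)$ and $W^s(\Orb)$ with
\begin{equation}\label{eq:moves}
A^qh(z)\ne h(z).
\end{equation}
In particular $z\notin\Orb$. Let $B^u$ and $B^s$ be the branches through $z$. Let $\gamma^u\subset B^u$ and $\gamma^s\subset B^s$ be the arcs from $z$ to $\psi^q(z)$. Let $\ell$ be the loop that follows $\gamma^u$ and returns along $\gamma^s$.

We claim that $\omega:=\eta[\ell]$ is nonzero. For a path $\gamma$, let $\delta(\gamma)\in\R^2$ be the displacement of a lift of $h\circ\gamma$. Then $\delta(\psi\gamma)=A\delta(\gamma)$. As $n\to\infty$, the arcs $\psi^{-qn}(\gamma^u)$ shrink to a point, so $A^{-qn}\delta(\gamma^u)\to0$. Thus $\delta(\gamma^u)$ lies in the expanding eigenline of $A$. In the same way, $\delta(\gamma^s)$ lies in the contracting eigenline. By \eqref{eq:moves}, $\delta(\gamma^u)\neq0$. Hence $\omega=\delta(\gamma^u)-\delta(\gamma^s)\ne0$.

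By Lemma \ref{lem:saddle}, some $\phi^k\psi^{ql}$ with $k\ge1$ is the identity on $B^u\cup B^s$. It fixes $\ell$, so $A^{ql}\omega=\omega$, and therefore $l=0$. Consequently $\phi^k$ fixes pointwise all the loops
\[
\ell_n=\psi^{qn}(\ell)\subset B^u\cup B^s .
\]
Their homology classes are $[\ell_n]=A^{qn}\omega+\omega'$, where $\omega'\in V^\perp$ does not depend on $n$.

We next show that $\ell_n$ crosses $c$ for all large $n$. If not, infinitely many of the classes $[\ell_n]$, $n\geq 0$, lie in one of the summands $H_1(L)$ and $H_1(R)$. Their directions converge to the expanding eigenline in $V\otimes\R$, which then lies in the real span of that summand. The eigenline is irrational and the summand is rational, so the summand contains all of $V$. This contradicts Lemma \ref{lem:curves}.

Take $n$ large, and set $\alpha=\ell_n$ and $\beta=\ell_{n+1}$, both based at $\psi^{q(n+1)}(z)$. Their images $A^{qn}\omega$ and $A^{q(n+1)}\omega$ under $\eta$ are linearly independent. Hence they generate a non-cyclic subgroup.
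\end{proof}

\para{Step 5: Passing to the strip}
We allow boundary and marked points in this step, for use in Section \ref{section:later}. Let $S$ be a compact connected oriented surface, $X$ a finite set of interior points, and $S^\circ=S\setminus X$. Let $c$ be a simple closed curve that cuts $S^\circ$ into two pieces $L$ and $R$, each of negative Euler characteristic. Let $x_1,\dots,x_m$ be essential, non-peripheral simple closed curves in $L$.

\begin{proposition}\label{prop:obstruction}
Let $f,\phi_1,\dots,\phi_m$ be homeomorphisms of $S$ that fix $\partial S\cup X$ pointwise and represent $T_c,T_{x_1},\dots,T_{x_m}$. Suppose that $f=\phi_1\cdots\phi_m$ and that $f$ commutes with every $\phi_i$. Then some $\phi_i$ is not pinned across $c$ in $S^\circ$.
\end{proposition}

\begin{proof}
Give $S^\circ$ a finite-area hyperbolic metric with geodesic boundary, and make $c$ and the $x_i$ geodesic. The universal cover $\widetilde S$ is a convex subset of the hyperbolic plane. Adding its ideal points gives a closed disk, and every lift of a homeomorphism of $S^\circ$ extends continuously to this disk \cite{CC}.

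Fix a lift $\tilde c$ of $c$ and a generator $T$ of its stabilizer in the deck group. Removing the two endpoints of $\tilde c$ from the closed disk leaves a strip, which we identify $T$-equivariantly with $\mathbb S$. Let $\widetilde L$ and $\widetilde R$ be the lifts of $L$ and $R$ adjacent to $\tilde c$.

Suppose that a homeomorphism is isotopic to one that is the identity on $R$. Then it has a lift commuting with the subgroup $\Stab(\widetilde R)$ of the deck group. This lift is unique, because a non-cyclic subgroup of the deck group has trivial centralizer. Let $F$ and $\Phi_i$ be these lifts of $f$ and $\phi_i$. They belong to $\mathcal H$. By uniqueness,
\[
F=\Phi_1\cdots\Phi_m,\qquad F\Phi_i=\Phi_iF .
\]

The map $F$ fixes the endpoints of the axes of hyperbolic elements of $\Stab(\widetilde R)$. So its translation number is $0$ on the boundary line on the side of $\widetilde R$. Since $f$ represents $T_c$, one of the maps $FT^{\pm1}$ commutes with $\Stab(\widetilde L)$. So the translation number of $F$ on the other boundary line is $\mp1$. By Proposition \ref{prop:twist}, some $\Phi_i$ is not narrow.

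It remains to prove that if $\phi_i$ is pinned across $c$, then $\Phi_i$ is narrow. Let $k,\alpha,\beta$ be as in the definition. A lift $\tilde z$ of their basepoint identifies $\alpha$ and $\beta$ with deck transformations, which generate a non-cyclic group $H$. Since $\alpha$ crosses $c$, we can choose $\tilde z$ so that the axis of $\alpha$ crosses $\tilde c$. Let $\Phi'$ be the lift of $\phi_i^k$ that fixes $\tilde z$. It commutes with $H$, and it fixes pointwise the bi-infinite lift of the loop $\alpha$ through $\tilde z$.

We claim that $\Phi'=\Phi_i^k$. The free homotopy class of each element of $H$ is fixed by $T_{x_i}^k$. Such a class cannot cross $x_i$, since otherwise its length would be unbounded under iteration of the twist. Hence every element of $H$ fixes a vertex of the tree dual to the lifts of $x_i$. As $H$ is finitely generated, it fixes a vertex \cite[\S I.6.5]{Serre}. In other words, $H$ stabilizes a component $\widetilde Y$ of the complement of the lifts of $x_i$.

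The map $\phi_i^k$ is isotopic to one supported near $x_i$, so it has a lift commuting with $\Stab(\widetilde Y)$. That lift and $\Phi'$ both commute with $H$, so they are equal. The axis of $\alpha$ lies in the closure of $\widetilde Y$ and crosses $\tilde c$. No lift of $x_i$ meets $\tilde c\cup\widetilde R$, so $\widetilde R\subset\widetilde Y$. Therefore $\Phi'$ commutes with $\Stab(\widetilde R)$, and the claim follows from uniqueness.

The bi-infinite lift of $\alpha$ converges at its two ends to the endpoints of the axis of $\alpha$. These lie on opposite boundary lines of $\mathbb S$. Thus $\Phi_i^k$ fixes pointwise a path joining the boundary lines, and $\Phi_i$ is narrow by Lemma \ref{lem:narrow}.
\end{proof}

We can now finish the proof of Theorem \ref{thm:main}. Suppose that $\sigma:\Gamma_{12}\to\Diff^r(\Sigma_g)$ is a lift of $\rho$, with $r>1$. Put $f=\sigma(t)$, $\phi_i=\sigma(s_i)$ and $\psi_i=\sigma(y_i)$. Each $\phi_i$ commutes with $\psi_i$, so it is pinned across $c$ by Proposition \ref{prop:pinned}. The other relations of $\Gamma_{12}$ say that $f=\phi_1\cdots\phi_{12}$ and that $f$ commutes with every $\phi_i$. This contradicts Proposition \ref{prop:obstruction}. \qed

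\section{Proof of Theorem \ref{thm:braid}}\label{sec:braid}\label{section:later}

A lift of $B_n$ restricts to a lift of $PB_n$. The inclusion $PB_4\to PB_n$ splits the map that forgets $n-4$ marked points, so a lift of $PB_n$ gives a lift of $PB_4$. It suffices to treat $PB_4$. Steps 1, 2, 3 and 5 of Section \ref{sec:proof} apply as stated. We need a new relation and a version of Step 4.

\para{Step 1: The relation}
Write $X_4=\{p_1,p_2,p_3,p_4\}$, and let $c$ be a curve surrounding $p_1,p_2,p_3$. Both sides of $c$ in $\D^2\setminus X_4$ have negative Euler characteristic. The lantern relation \cite[\S5.1]{FM} gives
\[
T_{x_1}T_{x_2}T_{x_3}=T_c,
\]
where each $x_i$ lies inside $c$ and surrounds two of these three points. Choose a curve $v_i$ that is disjoint from $x_i$, surrounds the two marked points outside $x_i$, and meets $c$ twice. We obtain a homomorphism $\Gamma_3\to PB_4$ by
\[
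t\mapsto T_c,\qquad s_i\mapsto T_{x_i},\qquad y_i\mapsto T_cT_{v_i}^{-1}.
\]

\para{Step 2: Produce fixed loops}

\begin{proposition}\label{prop:pinnedbraid}
Let $\phi,\psi\in\Diff^r(\D^2,\partial\D^2,X_4)$, $r>1$, be commuting representatives of $T_{x_i}$ and $T_cT_{v_i}^{-1}$. Then $\phi$ is pinned across $c$ in $\D^2\setminus X_4$.
\end{proposition}

\begin{proof}
Relabel the points so that $x_i$ surrounds $p_1$ and $p_2$. Collapse $\partial\D^2$ to a point $\infty$, and let $\widehat S$ be the double cover of the resulting sphere branched over $p_1,p_3,p_4,\infty$. This is a torus. The maps $\phi$ and $\psi$ lift to homeomorphisms $\hat\phi$ and $\hat\psi$ of $\widehat S$.

The curve $x_i$ surrounds just one branch point, so $\hat\phi$ acts on $H_1(\widehat S;\Z)=\Z^2$ by $\pm I$. Each of $c$ and $v_i$ lifts to two parallel essential curves, and a lift of $c$ meets a lift of $v_i$ once. So $\hat\psi$ acts by a matrix $A$ of trace $\pm6$.

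Theorem \ref{thm:franks} gives a degree-one map $h:\widehat S\to\T^2$ with $h\hat\psi=Ah$. As in Proposition \ref{prop:pinned}, there is an ergodic measure $\hat\mu$ on $\widehat S$ that projects to Lebesgue measure. It has no atoms, so it descends to an ergodic $\psi$-invariant measure $\mu$ on the interior of $\D^2$. Factor maps with finite fibers preserve entropy, so $\mu$ has positive entropy. Extend $\psi$ to a $C^r$ diffeomorphism of a closed surface containing $\D^2$, and let $\Orb$ be given by Theorem \ref{thm:katok}. Let $q$ be twice a positive integer for which the corresponding power of $\psi$ fixes $\Orb$ pointwise and preserves its branches.

Choose a point of $\supp\hat\mu$ whose image under $h$ is not periodic. It lies over an interior point of $\D^2\setminus X_4$ in $\supp\mu$. Near it we can find a lift $\hat z$ of a transverse intersection point $z$ of $W^u(\Orb)$ and $W^s(\Orb)$, with $A^qh(\hat z)\ne h(\hat z)$. The choice of $q$ implies that $z\notin\Orb$.

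The branches $B^u,B^s$ through $z$ contain no fixed points of $\psi$. Hence they lie in the interior of $\D^2\setminus X_4$, and $\Orb\subset\D^2$. The derivative of $\psi$ has eigenvalue $1$ along $\partial\D^2$, so $\Orb$ lies in the interior.

Each of the two branches has two lifts to $\widehat S$. By the choice of $q$, each lift is preserved by $\hat\psi^q$. Form the loop $\ell$ from the arcs of $B^u$ and $B^s$ between $z$ and $\psi^q(z)$. It lifts to a closed loop $\hat\ell$ through $\hat z$ and $\hat\psi^q(\hat z)$. The two arcs of $\hat\ell$ shrink to points under backward and forward iteration of $\hat\psi^q$, respectively. The displacement argument in Proposition \ref{prop:pinned} therefore shows that $\omega=[\hat\ell]\in\Z^2$ is nonzero.

By Lemma \ref{lem:saddle}, some $\phi^k\psi^{ql}$ with $k\ge1$ is the identity on $B^u\cup B^s$. Its lift sends $\hat\ell$ to itself or to the other lift of $\ell$, which has class $-\omega$. So $A^{ql}\omega=\pm\omega$, which forces $l=0$. Thus $\phi^k$ fixes pointwise the loops $\ell_n=\psi^{qn}(\ell)$.

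The loop $\ell_n$ has a closed lift in the class $A^{qn}\omega$. For large $n$, this class has nonzero algebraic intersection with a lift of $c$, so $\ell_n$ crosses $c$. The lifts of $\ell_n$ and $\ell_{n+1}$ pass through the common point $\hat\psi^{q(n+1)}(\hat z)$ and have independent homology classes. Hence $\ell_n$ and $\ell_{n+1}$ generate a non-cyclic subgroup of $\pi_1(\D^2\setminus X_4)$.
\end{proof}

A lift of $PB_4$ to $C^r$ diffeomorphisms would give a lift $\sigma$ of the homomorphism $\Gamma_3\to PB_4$. By Proposition \ref{prop:pinnedbraid}, all three maps $\sigma(s_i)$ would be pinned across $c$. They commute with their product $\sigma(t)$, and this contradicts Proposition \ref{prop:obstruction}. \qed

\begin{thebibliography}{BuCS22}

\bibitem[BCS13]{BCS} M.~Bestvina, T.~Church, and J.~Souto. Some groups of mapping classes not realized by diffeomorphisms. \emph{Comment. Math. Helv.} 88 (2013), 205--220.

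\bibitem[BuCS22]{BuCS} J.~Buzzi, S.~Crovisier, and O.~Sarig. Measures of maximal entropy for surface diffeomorphisms. \emph{Ann. of Math.} 195 (2022), 421--508.

\bibitem[CC15]{CC} J.~Cantwell and L.~Conlon. Hyperbolic geometry and homeomorphisms of surfaces. \emph{Geom. Dedicata} 177 (2015), 27--42.

\bibitem[Che19]{Chen19} L.~Chen. On the nonrealizability of braid groups by homeomorphisms. \emph{Geom. Topol.} 23 (2019), 3735--3749.

\bibitem[Che20]{Chen20} L.~Chen. Non-realizability of the pure braid group as area-preserving homeomorphisms. arXiv:2002.10918.

\bibitem[CM19]{CM} L.~Chen and V.~Markovic. Non-realizability of the Torelli group as area-preserving homeomorphisms. arXiv:1904.09490.

\bibitem[CK94]{CK} A.~Constantin and B.~Kolev. The theorem of Ker\'ekj\'art\'o on periodic homeomorphisms of the disc and the sphere. \emph{Enseign. Math.} 40 (1994), 193--204.

\bibitem[EE69]{EE} C.~Earle and J.~Eells. A fibre bundle description of Teichm\"uller theory. \emph{J. Differential Geom.} 3 (1969), 19--43.

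\bibitem[FM12]{FM} B.~Farb and D.~Margalit. \emph{A primer on mapping class groups}. Princeton University Press, 2012.

\bibitem[Fra70]{Franks} J.~Franks. Anosov diffeomorphisms. In \emph{Global Analysis}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 61--93.

\bibitem[FH09]{FH} J.~Franks and M.~Handel. Global fixed points for centralizers and Morita's theorem. \emph{Geom. Topol.} 13 (2009), 87--98.

\bibitem[Kat80]{Katok80} A.~Katok. Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES} 51 (1980), 137--173.

\bibitem[Kat96]{Katok96} A.~Katok. Hyperbolic measures and commuting maps in low dimension. \emph{Discrete Contin. Dynam. Systems} 2 (1996), 397--411.

\bibitem[Kop70]{Kopell} N.~Kopell. Commuting diffeomorphisms. In \emph{Global Analysis}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 165--184.

\bibitem[KT14]{KT} A.~Koropecki and F.~Tal. Strictly toral dynamics. \emph{Invent. Math.} 196 (2014), 339--381.

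\bibitem[MT18]{MT} K.~Mann and B.~Tshishiku. Realization problems for diffeomorphism groups. arXiv:1802.00490.

\bibitem[Mar07]{Markovic} V.~Markovic. Realization of the mapping class group by homeomorphisms. \emph{Invent. Math.} 168 (2007), 523--566.

\bibitem[M\v S08]{MS} V.~Markovic and D.~\v Sari\'c. The mapping class group cannot be realized by homeomorphisms. arXiv:0807.0182.

\bibitem[Mor87]{Morita} S.~Morita. Characteristic classes of surface bundles. \emph{Invent. Math.} 90 (1987), 551--577.

\bibitem[PY89]{PY} J.~Palis and J.-C.~Yoccoz. Rigidity of centralizers of diffeomorphisms. \emph{Ann. Sci. \'Ecole Norm. Sup.} 22 (1989), 81--98.

\bibitem[ST16]{ST} N.~Salter and B.~Tshishiku. On the non-realizability of braid groups by diffeomorphisms. \emph{Bull. Lond. Math. Soc.} 48 (2016), 457--471.

\bibitem[Ser80]{Serre} J.-P.~Serre. \emph{Trees}. Springer, 1980.

\end{thebibliography}

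\end{document}
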